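\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\de}{\delta}
\newcommand{\ep}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\pa}{\partial}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\KK}{\mathbb K}
\newcommand{\WA}{\mathbb A}
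\newcommand{\mc}{\mathcal}
\newcommand{\cO}{\mathcal O}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fc}{\mathfrak c}
\newcommand{\sa}{\mathsf a}
\newcommand{\se}{\mathsf e}
\newcommand{\sP}{\mathsf P}
\newcommand{\wt}{\widetilde}
\newcommand{\les}{\lesssim}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\norm}[1]{\Vert#1\Vert}

\title[Toroidal universes with viscous radiation]{On the future of toroidal universes filled with viscous radiation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study Einstein's equations, without cosmological constant, coupled to the causal viscous conformal fluid of Bemfica, Disconzi, and Noronha. We prove that every small perturbation of the radiation-dominated Friedmann solution on a three-torus is future geodesically complete, and we determine its asymptotics. No symmetry is assumed. The gravitational waves drive the rescaled torus either to the flat metric that minimizes the total energy, or to collapse at explicit logarithmic rates. Up to scale, every flat torus is the limit of arbitrarily small perturbations of any given Friedmann solution.
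\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the long-time dynamics of self-gravitating radiation with viscosity. The radiation is modeled by the stress-energy tensor
\begin{equation}
T_{\al\be}=(\ep+A)\Big(u_\al u_\be+\frac13\pi_{\al\be}\Big)-\eta\sigma_{\al\be}+u_\al Q_\be+u_\be Q_\al ,
\label{tensor}
\end{equation}
where
\begin{gather*}
A=\chi(3u^\mu\nabla_\mu\log\theta+\nabla_\mu u^\mu),\qquad
Q_\al=\la(\pi_\al^\mu\nabla_\mu\log\theta+u^\mu\nabla_\mu u_\al),\\
\sigma_{\al\be}=\pi_\al^\mu\pi_\be^\nu\Big(\nabla_\mu u_\nu+\nabla_\nu u_\mu-\frac23g_{\mu\nu}\nabla_\rho u^\rho\Big).
\end{gather*}
The velocity $u$ is a future-directed unit vector field for the Lorentzian metric $g$, and $\pi=g+u\otimes u$. The temperature $\theta>0$ is normalized so that the energy density is $\ep=3\theta^4$. Conformal symmetry requires the transport coefficients to have the form
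\begin{equation}
\eta=\eta_0\theta^3,\qquad \chi=a_1\eta,\qquad\la=a_2\eta
\label{coefficients}
\end{equation}
with constants $\eta_0,a_1,a_2$. We suppose that
\begin{equation}
\eta_0>0,\qquad a_1>4,\qquad a_2>\frac{3a_1}{a_1-1}.
\label{range}
\end{equation}
This is the interior of the causal and linearly stable range found in \cite{BDN18}.

\begin{convention}
We set $8\pi G=c=1$ and use the signature $(-,+,+,+)$. Greek indices are space-time indices, Latin indices are spatial, and $x^0=t$. We fix a torus $\TT^3$, the quotient of $\RR^3$ by an arbitrary lattice, with Euclidean metric $\se$. The set of non-zero covectors $k$ for which $e^{ik\cdot x}$ is defined on $\TT^3$ is denoted by $\KK$. A flat metric will always mean a Riemannian metric on $\TT^3$ with constant coefficients.
\end{convention}

The physical metric, temperature, and velocity $(\mathbf g,\boldsymbol\theta,\mathbf u)$ are required to solve
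\begin{equation}
\Ric(\mathbf g)=T[\mathbf g,\boldsymbol\theta,\mathbf u].
\label{EE}
\end{equation}
Since $T$ is trace-free, these are Einstein's equations with zero cosmological constant. Following \cite{Dis}, we call \eqref{EE} the viscous Einstein-conformal fluid (VECF) system. Its basic solution is the Friedmann--Lema\^itre--Robertson--Walker (FLRW) model of the radiation era,
\begin{equation}
\mathbf g=t^2(-dt^2+\se),\qquad\boldsymbol\theta=t^{-1},\qquad\mathbf u=t^{-1}\pa_t\qquad\text{on }(0,\infty)\times\TT^3 .
\label{FLRW}
\end{equation}
In terms of the proper time $\mathsf t=t^2/2$, its scale factor grows like $\mathsf t^{1/2}$. We determine what happens to all solutions that start near \eqref{FLRW}.

\medskip
\textbf{Main Result.} \emph{(Theorems \ref{thm_global}, \ref{thm_asymptotics}, and \ref{thm_instability}.) Every sufficiently small perturbation of \eqref{FLRW} is future geodesically complete. Its gravitational waves carry infinitely many asymptotically conserved quantities, and these decide the fate of the rescaled torus, which either converges to a flat torus or collapses at an explicit logarithmic rate. Up to scale, any flat torus occurs as the limit for arbitrarily small perturbations.}
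\medskip

Tensor \eqref{tensor} is due to Bemfica, Disconzi, and Noronha \cite{BDN18}, and is the first of the causal first-order theories now known as BDNK theories \cite{BDN22,Kov}. Causality and local existence for the VECF system were proved in Gevrey classes in \cite{BDN18,Dis}, and the local theory was later brought to Sobolev spaces \cite{BDN22,BDRS}. See \cite{DIM} for the constraint equations and \cite{DisRev} for a survey. On a fixed Minkowski background, Sroczinski \cite{Sro} and Freist\"uhler and Sroczinski \cite{FS24} obtained global solutions near equilibrium. We are not aware of an earlier global result for the VECF system without symmetry.

Viscosity matters for this problem. Speck \cite{Speck} showed that an ideal radiation fluid on a fixed background expanding at the rate \eqref{FLRW} forms shocks from arbitrarily small perturbations. This is in contrast with the case of a positive cosmological constant, where the expansion alone stabilizes the fluid \cite{LVK,RS}.

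The gravitational field presents a separate difficulty. Stability theorems for decelerating FLRW solutions on $\TT^3$ are recent. Bernhardt \cite{Ber} treated a scalar field with scale factor $\mathsf t^p$, $2/3<p<1$, and Bernhardt, Fajman, and Wyatt \cite{BFW} reached $p=2/3$ with a polytropic fluid. In these results the gravitational waves become negligible, and the rescaled metric stays near its initial value. For $p=1/2$, Taylor \cite{TayM} proved stability for massless Vlasov matter on $\RR^3$ in spherical symmetry, where there are no gravitational waves, and the massless Boltzmann equation on the fixed background \eqref{FLRW} was treated in \cite{STV}.

The exponent $p=1/2$ is critical. Gravitational waves on a torus cannot disperse, and their energy is redshifted at exactly the same rate as that of the radiation. They therefore act on the background forever. In the homogeneous Bianchi VII$_0$ models with an ideal radiation fluid, which contain a single standing wave, this produces the logarithmic corrections found by Doroshkevich, Lukash, and Novikov \cite{DLN} and established by Nilsson, Hancock, and Wainwright \cite{NHW}. That behavior corresponds to the case $d=1$ of Theorem \ref{thm_asymptotics}.

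\section{Statement of the results}

We use the notion of initial data of \cite{Dis}.

\begin{definition}
An initial data set on $\TT^3$ is a smooth collection $\mc I=(g_0,K,\ep_0,\ep_1,v_0,v_1)$ with the following meaning. If $n$ is the future unit normal, then $g_0$ is the induced metric, $K=\frac12\mc L_n\mathbf g$ is the second fundamental form, $\ep_0>0$ and $\ep_1$ are the energy density and its derivative along $n$, and $v_0$ and $v_1$ are the tangential parts of $\mathbf u$ and $\nabla_n\mathbf u$. The data must satisfy the constraints
\[
R_{g_0}-|K|^2+(\tr K)^2=2T(n,n),\qquad\dive K-d\tr K=T(n,\cdot).
\]
\end{definition}

The data induced by \eqref{FLRW} on $\{t=1\}$ are $(\se,\se,3,-12,0,0)$. We measure the distance to them by
\[
\de=\norm{(g_0-\se,\ \ep_0-3,\ v_0)}_{H^{s+1}}+\norm{(K-\se,\ \ep_1+12,\ v_1)}_{H^s}.
\]
There are many data sets with small $\de$. Indeed, $T(n,n)$ and $T(n,\cdot)$ are affine in $(\ep_1,v_1)$, with linear part $(\frac14\chi\ep_1,-\la v_1)$ at the FLRW data. Hence $(g_0,K,\ep_0,v_0)$ can be chosen freely near the FLRW values, and the constraints then determine $(\ep_1,v_1)$ algebraically.

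\begin{theorem}\label{thm_global}
There is an integer $s$ with the following property. Assume \eqref{coefficients} and \eqref{range}. Then there exist $\de_0,C>0$ such that every initial data set with $\de\le\de_0$ has a globally hyperbolic future development
\[
\mathbf g=t^2g,\qquad\boldsymbol\theta=t^{-1}\theta,\qquad\mathbf u^\al=t^{-1}u^\al\qquad\text{on }[1,\infty)\times\TT^3,
\]
for which the following holds.

1) The metric $\mathbf g$ is future causally geodesically complete.

2) Let $\ga(t)$ be the flat metric obtained by averaging $g_{ij}(t,\cdot)$ over $\TT^3$. In the norm defined by $dt^2+\ga(t)$,
\[
|g-(-dt^2+\ga)|+t|\pa g|+|\theta-1|+|u-\pa_t|+|\log\det\ga|\le C\de .
\]

3) The functions $g_{\al\be}$, $\log\theta$, and $u_i$ differ from their spatial averages by at most $C\de t^{-9/10}$ in $H^s(\TT^3)$.
\end{theorem}

The theorem does not say that $\ga(t)$ stays close to $\se$, and this is false in general. To describe the motion of $\ga$, we attach to each $k\in\KK$ the wave action, or graviton number, $\mc N_k(t)$. It is a quadratic expression in the $k$-th Fourier coefficients of $tg$ and $\pa_t(tg)$, defined in \eqref{number} below.

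\begin{theorem}\label{thm_asymptotics}
For the solutions of Theorem \ref{thm_global}, the limits $n_k=\lim_{t\to\infty}\mc N_k(t)$ exist, and $0\le n_k\le C\de^2|k|^{-22}$. As $t\to\infty$, $\det\ga$ converges, and $|g-(-dt^2+\ga)|+t|\pa_t\ga|\to0$ uniformly. Let $\mc V$ be the span of $\{k:n_k>0\}$ and let $d=\dim\mc V$.

1) If $d=3$, then $\ga(t)$ converges to a flat metric $\ga_\infty$, but $t\pa g$ does not tend to zero. The limit shape $(\det\ga_\infty)^{-1/3}\ga_\infty$ is the unique minimizer, among flat metrics of determinant one, of
\begin{equation}
E(\ga)=\sum_{k\in\KK}n_k|k|_\ga+\Phi(|J|_\ga^2).
\label{energy}
\end{equation}
Here $J=-\frac12\sum n_kk$ is the final momentum of the fluid, and $\Phi$ is the explicit function \eqref{Phi}, which accounts for its kinetic energy.

2) If $d=1$ or $d=2$, then the torus collapses. For every non-zero covector $k\in\mc V$ and every non-zero vector $X$ annihilated by $\mc V$,
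\[
|k|_{\ga(t)}\asymp(\log t)^{-1},\qquad|X|_{\ga(t)}\asymp(\log t)^{-d/(3-d)}\qquad\text{as }t\to\infty .
\]

3) If $d=0$, then $\ga(t)$ converges to a flat metric within distance $C\de$ of $\se$.
\end{theorem}

Here $\asymp$ means that the ratio of the two sides stays between positive constants, which may depend on the solution.

The minimizer of the sum in \eqref{energy} does not change when all $n_k$ are multiplied by the same number. A smaller perturbation therefore needs more time to deform the torus, but it does not deform it less.

\begin{theorem}\label{thm_instability}
Among the data of Theorem \ref{thm_global}, those with $d=3$ form an open set, on which the limit shape is continuous. For every flat metric $\ga_*$ of determinant one, there is a sequence of initial data sets, converging in $C^\infty$ to the FLRW data, for which $d=3$ and the limit shape is exactly $\ga_*$. There are also such sequences with $d=1$ and with $d=2$.
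\end{theorem}

\begin{remark}
Thus \eqref{FLRW} is stable as far as the local quantities in Theorem \ref{thm_global} are concerned, while the shape of its spatial slices is unstable. We do not prove that the data with $d=3$ are dense, and we do not optimize $s$. The boundary of the range \eqref{range} is not covered. It includes the value $a_1=4$ considered in \cite{Dis}, for which a characteristic speed vanishes.
\end{remark}

The proof of Theorem \ref{thm_global} has three parts. First, viscosity damps the inhomogeneous part of the fluid, and an energy estimate controls high norms of $t\pa g$ up to a small power of $t$, \emph{provided} that $t|\pa g|$ stays small. Second, a normal form argument shows that the $\mc N_k$ are almost conserved and that $\ga$ obeys a damped Newton equation with potential $E$. Third, we recover the smallness of $t|\pa g|$. This is the delicate point, because the drift of $\ga$ blueshifts some of the waves by factors that admit no uniform bound. Proposition \ref{prop_drift} shows that a large deformation can only take place after a correspondingly large loss of wave energy.

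Several ingredients come from earlier work. Gauge source functions that create damping go back to Ringstr\"om \cite{Rin}; see \cite{Hintz} for the damping of pure gauge waves, and \cite{Ber,BFW} for the separate treatment of spatial averages. The dissipativity properties in Lemma \ref{lemma_fluid} are those identified in \cite{FS21,FS24,Sro}. We prove them in the form that we need. The conservation of graviton number and the effective stress of gravitational waves were derived formally by Isaacson \cite{Isa} and Choquet-Bruhat \cite{CB}. The underlying algebra is the weak null structure of \cite{LR}, and the normal forms are in the spirit of \cite{Sha}. The minimization of $\sum n_k|k|_\ga$ is the problem behind Petty's minimal surface area position \cite{Petty}.

\section{Proof of Theorem \ref{thm_global}}

The proof uses several parameters, chosen in the following order. The integer $s$ and a small exponent $\ka>0$ are absolute constants, fixed in Notation \ref{notation_O}. A gauge parameter $\fd\in(0,1)$ is then chosen small, a time $t_0$ is chosen large, and finally $\de$ is small. We put $\de_1=\de^{2/3}$. Constants in $\les$ and $O(\cdot)$ do not depend on $\de$, on $t$, or on the solution.

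\subsection{The equations of motion}

Write $\mathbf g=t^2g$, $\boldsymbol\theta=\theta/t$, and $\mathbf u^\al=u^\al/t$. By the conformal covariance of \eqref{tensor} (see \cite{BDN18}), we have $T[\mathbf g,\boldsymbol\theta,\mathbf u]=t^{-2}T[g,\theta,u]$, and the first tensor is divergence-free for $\mathbf g$ if and only if $T=T[g,\theta,u]$ is divergence-free for $g$. Our unknowns are $g$ and
\[
U=(\phi,v),\qquad\phi=\log\theta,\qquad v_i=g_{i\al}u^\al .
\]
We split $T=T^{(0)}+T^{(1)}$, where $T^{(0)}=\theta^4(4u\otimes u+g)$ and $T^{(1)}$ is linear in $(\pa g,\pa U)$.

Let $\Ga^\al=g^{\mu\nu}\Ga^\al_{\mu\nu}$ and $w^\al=g^{0\al}+\de^\al_0$. We impose the gauge condition
\begin{equation}
\mc D^\al[g]:=\Ga^\al-\frac{2(1+\fd)}{t}w^\al=0 .
\label{gauge}
\end{equation}
In Appendix \ref{app_derivation} we show that every metric satisfies
\begin{gather}
2\Ric(t^2g)-\mc L_{\mc D}g-\frac2t\mc D^0g=\mc P[g]+\frac2{t^2}G(g),
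\label{identity}\\
\mc P[g]:=-g^{\mu\nu}\pa_\mu\pa_\nu g+\frac2t\pa_tg+\frac{2\fd}t\mc L_wg+2\mc Q(\pa g,\pa g).\nonumber
\end{gather}
Here $\mc Q$ is the symmetric bilinear form \eqref{Q}, and $G(g)$ contains no derivatives. The reduced system is
\begin{gather}
\mc P[g]=2t^{-2}(T-G(g)),\label{wave}\\
\nabla^\al T_{\al\be}=0.\label{fluid}
\end{gather}
It is invariant under constant linear changes of the spatial coordinates. For every flat metric $\ga$, it has the constant solution $g=-dt^2+\ga$, $U=0$. Equation \eqref{fluid} has the form
\[
\mathfrak B^{\mu\nu}\pa_\mu\pa_\nu U+\mathfrak A^\mu\pa_\mu U+\mathfrak C^{\mu\nu}\pa_\mu\pa_\nu g=(\text{linear in }\pa g)+(\text{quadratic in }\pa g,\pa U),
\]
with coefficients analytic in $(g,U)$.

Freeze the coefficients at a state whose deviation from $(-dt^2+\se,0)$ is $y$. Consider the solutions $\widehat U(t)e^{ik\cdot x}$ of $\mathfrak B^{\mu\nu}\pa_\mu\pa_\nu U+\mathfrak A^\mu\pa_\mu U=0$, and let $\omega=k/|k|$. The vector $(\widehat U,\pa_t\widehat U)$ solves a linear ODE whose matrix we call $\mc A(y,k)$. The matrix for $(|k|\widehat U,\pa_t\widehat U)$ has the form $|k|\mc A_1(y,\omega)+\mc A_0(y,\omega)$. The next lemma is proved in Appendix \ref{app_determinant}.

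\begin{lemma}\label{lemma_fluid}
(i) For small $y$, the matrix $\mc A_1$ is diagonalizable, with imaginary eigenvalues $ic_j(y,\omega)$ of constant multiplicity. At $y=0$ we have $0<|c_j|<1$.

(ii) At $y=0$, its spectral projectors $\Pi_j$ satisfy $\re(\Pi_j^*\Pi_j\mc A_0\Pi_j)\le-c\,\Pi_j^*\Pi_j$ for some $c>0$.

(iii) For $k$ in any fixed bounded set and $y$ sufficiently small, $|e^{t\mc A(y,k)}|\le Ce^{-c|k|^2t}$ for all $t\ge0$.
\end{lemma}

\subsection{Initial data and the local solution}

On $\{t=1\}$ we put $g_{00}=-1$, $g_{0i}=0$, $g_{ij}=(g_0)_{ij}$, and $\pa_tg_{ij}=2(K-g_0)_{ij}$. We choose $\pa_tg_{0\al}$ so that $\mc D=0$, and we read off $U$ and $\pa_tU$ from $\mc I$. The resulting data are $O(\de)$-close to the constant solution in $H^{s+1}\times H^s$.

The principal symbol of \eqref{wave}--\eqref{fluid} is block triangular. By Lemma \ref{lemma_fluid}(i), near the constant solutions its two diagonal blocks have disjoint sets of characteristic roots, and none of the roots is zero. Taking $(g,U,\pa g,\pa U)$ as the unknown only adds the semisimple eigenvalue zero. We thus obtain a first-order system to which Theorem \ref{thm_local} applies. It has a smooth local solution. For any fixed $t_0$ and small $\de$, this solution exists on $[1,t_0]$ and is $C_{t_0}\de$-close there to the constant solution in $H^{s+1}\times H^s$.

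The gauge propagates in the usual way. By \eqref{identity}, the constraints imply $\pa_t\mc D=0$ at $t=1$. The Bianchi identity and \eqref{fluid} give a linear homogeneous system of wave equations for $\mc D$. Hence $\mc D\equiv0$, and \eqref{EE} holds.

\subsection{The moving frame}

For a function $F$ on $\TT^3$, let $\bar F$ be its average and $\wt F=F-\bar F$. For tensors we apply this to the coordinate components, so that $\ga_{ij}=\bar g_{ij}$. Define a matrix $L(t)$ by $L(1)=\ga(1)^{-1/2}$ and $\pa_tL=-\frac12L(\pa_t\ga)\ga^{-1}$. Then
\begin{equation}
L\ga L^T=I,\qquad|k|_\ga=|Lk|,\qquad t\pa_tL=-\tfrac12\Theta L,\quad\text{where }\Theta:=tL(\pa_t\ga)L^T .
\label{frame}
\end{equation}
The vector $\pa_t$ and the rows of $L$ form an orthonormal frame for $dt^2+\ga$. \emph{Norms of tensors refer to this frame}, except that $|k|$ is the Euclidean length of $k\in\KK$.

Space-time derivatives $\pa$ and spatial derivatives $D$ are taken in the fixed coordinates, and the resulting tensors are then expressed in the frame. We write
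\[
y=(g+dt^2-\ga,\ U),\qquad\pa y:=(\pa g,\pa U).
\]
By linear invariance, the equations have the same form in frame components as they have near the Minkowski metric, with $y$ as the perturbation. Differentiating the frame components of a tensor in time produces an additional term, bounded by $C|\Theta|/t$ times the tensor.

We denote by $\norm{\cdot}$ the $L^2$ norm for the fixed normalized measure on $\TT^3$, and by $\norm{\cdot}_\WA$ the sum of the moduli of the Fourier coefficients.

\begin{assumption}\label{bootstrap}
The solution exists on $[1,\mc T]$, where $\mc T\ge t_0$, and satisfies there
\[
|\log\det\ga|+\norm y_\WA+t\norm{\pa g}_\WA+t^{3/4}\big(\norm{\pa U}_\WA+\norm{\wt y}_\WA\big)\le\de_1 .
\]
\end{assumption}

We shall improve $\de_1$ to $C\de$, with $C$ independent of $\mc T$. By \eqref{frame} we have $|L|+|L^{-1}|\les t^{C\de_1}$. For small $\de$, any fixed power of this quantity is therefore $\les t^\ka$. So a factor $t^\ka$ pays for any fixed number of applications of Poincar\'e's inequality, and for passing between frame and coordinate components.

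\subsection{Energy estimates}

\begin{proposition}\label{prop_energy}
In the fixed coordinates, $\norm{\wt y}_{H^s}+\norm{\pa\wt y}_{H^s}\les\de t^{-1+3\ka}$ on $[1,\mc T]$.
\end{proposition}

\begin{proof}
Let $\mc X=\norm{D^s\pa g}$ and $\mc Y=\norm{D^s\pa U}$. It suffices to prove $\mc X+\mc Y\les\de t^{-1+2\ka}$ for $t\ge t_0$. In this proof, constants are independent of $\fd$ and $t_0$ unless indicated. We use the product estimates \eqref{Moser}, and the bound $\norm{D^sy}\les t^\ka(\mc X+\mc Y)$.

\emph{Step 1: the metric.} Divide \eqref{wave} by $-g^{00}$ and apply $D^s$. With $f=D^sg$ and $\Box_0=(g^{00})^{-1}g^{\mu\nu}\pa_\mu\pa_\nu$, we find
\[
\Big\Vert\Box_0f+\frac2t\pa_tf\Big\Vert\les\frac{\fd+\de_1}t\mc X+t^{-2+\ka}(\mc X+\mc Y).
\]
Moreover, $\Box_0(tf)=t\Box_0f+2\pa_tf+O(\de_1|Df|)$. Define $\mc G\ge0$ by
\[
\mc G^2=\int\big(-g^{00}|\pa_t(tf)|^2+g^{ij}\pa_i(tf)\cdot\pa_j(tf)\big).
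\]
Since $\norm f\les t^\ka\norm{Df}$, the quantity $\mc G$ is comparable to $t\mc X$. The standard energy identity gives the following inequality with $C(\fd+\de_1)$ in place of the first $\ka$. We fix $\fd$ so small that $C(\fd+\de_1)\le\ka$, and obtain
\begin{equation}
\pa_t\mc G\le\frac\ka t\mc G+Ct^{-1+\ka}(\mc X+\mc Y).
\label{G}
\end{equation}

\emph{Step 2: high frequencies of the fluid.} Let $|D|$ be the Fourier multiplier $|Lk|$, and let $\Op$ be the quantization of Appendix \ref{app_tools}. Eliminate $\pa_t^2g$ from \eqref{fluid} using \eqref{wave}, solve for $\pa_t^2U$, and apply $D^s$. The frame components of
\[
X_1=(|D|D^sg,\ \pa_tD^sg),\qquad X_2=(|D|D^sU,\ \pa_tD^sU)
\]
then satisfy
\begin{align*}
\pa_tX_1&=\Op(\mc W)|D|X_1+F_1,\\
\pa_tX_2&=\Op(\mc A_1)|D|X_2+\mc A_0(0,D)X_2+\Op(\mc C)|D|X_1+F_2,
\end{align*}
with $\norm{F_j}\les\mc X+(\de_1+t^{-1})\mc Y$. The symbols $\mc W$ and $\mc C$ depend on $(y,\omega)$, and the eigenvalues of $\mc W$ are close to $\pm i$.

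The term with $\mc C$ would lose a derivative, so we remove it. The spectra of $\mc A_1$ and $\mc W$ are disjoint. Hence there is a unique symbol $\mc M$ with $\mc A_1\mc M-\mc M\mc W=\mc C$, and it is analytic in $y$. By Lemma \ref{lemma_calculus}, $Y=X_2+\Op(\mc M)X_1$ solves
\[
\pa_tY=\Op(\mc A_1)|D|Y+\mc A_0(0,D)Y+F_3,\qquad\norm{F_3}\les\mc X+(\de_1+t^{-1})\norm Y .
\]
Let $\mc H=\sum_j\Pi_j^*\Pi_j$. This matrix is positive definite, and $\mc H\mc A_1$ is skew-Hermitian for all small $y$. At $y=0$, define the Hermitian matrices
\[
\mc E=\mc H\mc A_0+\mc A_0^*\mc H,\qquad\mc H_1=\sum_{j\ne l}\frac{i}{c_l-c_j}\Pi_j^*\mc E\Pi_l .
\]
By Lemma \ref{lemma_fluid}(ii), $\mc E+\mc H_1\mc A_1+\mc A_1^*\mc H_1=\sum_j\Pi_j^*\mc E\Pi_j\le-cI$ at $y=0$. For a large constant $R$, the functional
\[
\mc F=\re\big([\Op(\mc H)+(R+|D|)^{-1}\mc H_1(D)]Y,\ Y\big)_{L^2}
\]
is comparable to $\norm Y^2$. On frequencies above $R^2$ we have $|D|(R+|D|)^{-1}=1+O(R^{-1})$. Therefore Lemma \ref{lemma_calculus} yields
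\[
\pa_t\mc F\le\big(-c+C(\de_1+t^{-1}+R^{-1})\big)\norm Y^2+C\mc X\norm Y+C\norm{1_{|D|\le R^2}Y}^2 .
\]
We fix $R$ large. For $t\ge t_0$, with $t_0$ large, we get
\begin{equation}
\pa_t\mc F\le-c\mc F+C\mc X^2+C\norm{1_{|D|\le R^2}X_2}^2,\qquad\mc Y\les\mc F^{1/2}+\mc X .
\label{F}
\end{equation}

\emph{Step 3: low frequencies of the fluid.} Let $\rho$ be a smooth compactly supported function equal to one on $[0,R^2]$. For $k\in\KK$, let $V_k$ be $\rho(|Lk|)$ times the $k$-th Fourier coefficient of $(U,\pa_tU)$. Freeze the coefficients of the fluid equation at $\bar y(t)$. By Assumption \ref{bootstrap},
\[
\pa_tV_k=\mc A(\bar y,Lk)V_k+F_k,\qquad
\norm{(F_k)}_{\ell^2}\les\norm{\pa\wt g}+\norm{D\pa g}+t^{-3/4}\big(\norm{\wt y}+\norm{\pa\wt y}+\norm{D\pa y}\big).
\]
With $\mc A=\mc A(\bar y,Lk)$, let $S_k=\int_0^\infty e^{z\mc A^*}e^{z\mc A}\,dz$, so that $\mc A^*S_k+S_k\mc A=-I$. By Lemma \ref{lemma_fluid}(iii), $1\les S_k\les|Lk|^{-2}$ on the support of $\rho$. Differentiating the equation for $S_k$ gives
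\[
|\pa_tS_k|\les|Lk|^{-4}|\pa_t\mc A|\les\de_1t^{-3/4+\ka}.
\]
Thus $\mc F_0=\sum_kV_k^*S_kV_k$ satisfies
\begin{equation}
\pa_t\mc F_0\le-ct^{-\ka}\mc F_0+Ct^\ka(\mc X^2+t^{-3/2}\mc Y^2),\qquad\norm{1_{|D|\le R^2}X_2}^2\les\mc F_0 .
\label{F0}
\end{equation}

\emph{Step 4: conclusion.} Let $M_1$ and $M_2$ be the suprema of $t^{-\ka}\mc G$ and $t^{1-2\ka}\mc F^{1/2}$ on $[t_0,\mc T]$. Then $\mc X\les t^{-1+\ka}M_1$ and $\mc Y\les t^{-1+2\ka}(M_1+M_2)$. Integrating \eqref{G} gives the first inequality below. Integrating \eqref{F0} and then \eqref{F} gives the second:
\[
M_1\le C_{t_0}\de+Ct_0^{-1/2}(M_1+M_2),\qquad M_2\le C_{t_0}\de+CM_1+Ct_0^{-1/2}M_2 .
\]
Fixing $t_0$ large, we conclude that $M_1+M_2\les\de$.
\end{proof}

\subsection{The gravitational waves}

From now on, constants may depend on $\fd$ and $t_0$. Indices are moved with the homogeneous metric $\bar g$. Its lapse and shift are denoted by $N$ and $\be$, and its covariant derivative by $\bar\nabla$. We put $\sa=(\det\ga)^{1/6}$, so that $\sqrt{-\det\bar g}=N\sa^3$.

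\begin{notation}\label{notation_O}
We write $F=\cO(t^{-a})$ if the Fourier coefficients of $F$, including the average, satisfy
\[
|F_k|\les\de\,t^{-a+C_0\ka}(1+|k|)^{-s+C_0},
\]
where $C_0$ is an absolute constant, independent of $s$ and $\ka$. We use the same notation for families indexed by $k$. Products obey $\cO(t^{-a})\cO(t^{-b})=\de\,\cO(t^{-a-b})$. The constant $C_0$ increases finitely many times below. We fix $\ka$ and $s$ so that its final value satisfies $C_0\ka\le1/10$ and $s-C_0\ge22$.
\end{notation}

Proposition \ref{prop_energy}, together with the equations solved for $\pa_t^2y$, gives
\begin{equation}
\wt y,\ \pa\wt y,\ \pa^2\wt y=\cO(t^{-1}),\qquad|\pa_t^2\bar g|\les\de_1t^{-2+C_0\ka},\qquad|\pa_t^2\bar U|\les\de_1t^{-3/4}.
\label{basic}
\end{equation}
Terms linear in $\wt g$ have zero average, so averaging \eqref{gauge} gives
\begin{equation}
\mc D[\bar g]=\cO(t^{-2}).
\label{mean_gauge}
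\end{equation}
Let $\psi=t\wt g$. Taylor expansion of \eqref{wave} around $(\bar g,\bar U)$ yields
\begin{gather}
\mc P[\bar g]+\mc P'[\bar g]\wt g+t^{-2}\mc B=2t^{-2}\big(T[\bar g,\bar U]-G(\bar g)\big)+\cO(t^{-3}),
\label{expansion}\\
\mc B:=\psi^{\mu\nu}\pa_\mu\pa_\nu\psi+2\mc Q(\pa\psi,\pa\psi).\nonumber
\end{gather}
The linearization $\mc P'$ is computed in Lemma \ref{lemma_linearization}. Using it and \eqref{mean_gauge}, the part of \eqref{expansion} with zero average becomes
\begin{gather}
\bar\nabla^\mu\bar\nabla_\mu\psi_{\al\be}=2\pa_{(\al}(Z\psi)_{\be)}+t^{-1}\wt{\mc B}_{\al\be}+\cO(t^{-2}),
\label{psi}\\
(Z\psi)^\be:=\psi^{\mu\nu}\bar\Ga^\be_{\mu\nu}-\frac{2\fd}t\psi^{0\be},\nonumber
\end{gather}
where $\bar\Ga^\be_{\mu\nu}$ are the Christoffel symbols of $\bar g$.

For each $k\in\KK$ there are two $\bar g$-null covectors $\xi(t)$ with spatial part $k$. They are given by
\[
\xi_0=\be\cdot k\mp N|k|_\ga,\qquad\xi^0=\pm|k|_\ga/N .
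\]
If $\xi$ is one of them, $\xi^*$ denotes the other. Define amplitudes $b_\xi(t)$ in terms of the Fourier coefficients $\psi_k$ by
\[
\psi_k=b_\xi+b_{\xi^*},\qquad\pa_t\psi_k=i\xi_0b_\xi+i\xi_0^*b_{\xi^*}.
\]
Then $b_\xi=\cO(1)$, the amplitude $b_{-\xi}$ is the complex conjugate of $b_\xi$, and $\pa_\al\psi=\sum_\xi i\xi_\al b_\xi e^{ik\cdot x}$. Differentiating the two defining relations gives
\begin{equation}
(\bar g^{\mu\nu}\pa_\mu\pa_\nu\psi)_k=2i\xi^0(\pa_t-i\xi_0)b_\xi+i\bar g^{00}\big((\pa_t\xi_0)b_\xi+(\pa_t\xi_0^*)b_{\xi^*}\big).
\label{diagonal}
\end{equation}
In particular, by \eqref{psi},
\begin{equation}
(\pa_t-i\xi_0)b_\xi=\cO(t^{-1}),\qquad\pa_\mu\pa_\nu\psi=-\sum_\xi\xi_\mu\xi_\nu b_\xi e^{ik\cdot x}+\cO(t^{-1}).
\label{slow}
\end{equation}

For symmetric tensors $b,b'$ we set
\[
\langle b,b'\rangle=b^{\mu\nu}b'_{\mu\nu}-\tfrac12\tr b\,\tr b',\qquad\fc_\xi(b)_\be=\xi^\mu b_{\mu\be}-\tfrac12\xi_\be\tr b .
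\]
The graviton number is
\begin{equation}
\mc N_k=N\sa^3\xi^0\langle b_\xi,b_{-\xi}\rangle=\sa^3|k|_\ga\langle b_\xi,b_{-\xi}\rangle,
\label{number}
\end{equation}
where $\xi$ has spatial part $k$ and $\xi^0>0$.

\begin{lemma}\label{lemma_polarization}
We have $\fc_\xi(b_\xi)=\cO(t^{-1})$.
\end{lemma}

\begin{proof}
By \eqref{gauge} and \eqref{basic}, the expression $\bar g^{\mu\nu}(\pa_\mu\psi_{\nu\be}-\frac12\pa_\be\psi_{\mu\nu})$ and its time derivative are both $\cO(t^{-1})$. Write $\fc=\fc_\xi(b_\xi)$ and $\fc^*=\fc_{\xi^*}(b_{\xi^*})$. In view of \eqref{slow}, this says that $\fc+\fc^*$ and $\xi_0\fc+\xi_0^*\fc^*$ are $\cO(t^{-1})$. Finally, $|\xi_0-\xi_0^*|=2N|k|_\ga\gtrsim t^{-\ka}$.
\end{proof}

Next we remove the oscillating terms. Let $\xi$ be one of our null covectors, or zero. Consider a monomial $t^{-1}c(t)b_{\xi'}$ or $t^{-1}c(t)b_{\xi'}b_{\xi''}$ whose total spatial frequency is that of $\xi$. Suppose that $|c|+t|\pa_tc|\les t^{C_0\ka}k_*^{C_0}$, where $k_*$ is the largest length of the wave vectors involved. Its phase is $\Omega=\xi_0'-\xi_0$ or $\Omega=\xi_0'+\xi_0''-\xi_0$, respectively. We call the monomial resonant if $\Omega\equiv0$.

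\begin{lemma}\label{lemma_normal}
In a resonant monomial, all the covectors are proportional. A sum over frequencies of non-resonant monomials can be written as $(\pa_t-i\xi_0)r_\xi+\cO(t^{-2})$, with $r_\xi=\cO(t^{-1})$.
\end{lemma}

\begin{proof}
The shift cancels in $\Omega$. If only two non-zero covectors are involved, then $\Omega\equiv0$ or $|\Omega|=2N|k'|_\ga$. If there are three, then $\Omega=N(\pm|k|_\ga\pm|k'|_\ga\pm|k''|_\ga)$ with $k=k'+k''$.

For collinear $k',k''$, either $\Omega\equiv0$ or $|\Omega|/N$ is twice one of the three lengths. For non-collinear $k',k''$ we use Heron's formula. The product of the moduli of the four sums $|k|_\ga\pm|k'|_\ga\pm|k''|_\ga$ equals $4|Lk'\times Lk''|^2$. This is $\gtrsim t^{-\ka}$, because $k'$ and $k''$ belong to a lattice. Thus in all cases either $\Omega\equiv0$ or $|\Omega|\gtrsim t^{-2\ka}k_*^{-3}$.

If $\Omega\equiv0$, the covectors are proportional, since a sum of two null covectors is null or zero only if they are. Otherwise, let $r_\xi$ be the sum of the monomials, each divided by its $i\Omega$. The claim follows from \eqref{slow} and the bound $|\pa_t\Omega|\les t^{-1+\ka}k_*$.
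\end{proof}

By Lemmas \ref{lemma_polarization} and \ref{lemma_algebra}(ii), the resonant part of $\mc B$ at $\xi$ is
\begin{equation}
\frac12\sum_{\xi'+\xi''=\xi}\langle b_{\xi'},b_{\xi''}\rangle\,\xi'\otimes\xi''+\cO(t^{-1}).
\label{resonant}
\end{equation}

\begin{proposition}\label{prop_waves}
There are constants $0\le n_k\les\de^2|k|^{-22}$ such that, on $[1,\mc T]$,
\begin{gather}
|\mc N_k(t)-n_k|\les\de^2t^{-9/10}|k|^{-22},\label{conservation}\\
t\norm{\pa\wt g}_\WA\les\de+\sum_k(n_k|k|_\ga)^{1/2}.\label{Wiener}
\end{gather}
\end{proposition}

\begin{proof}
Insert \eqref{diagonal} into \eqref{psi}. The terms linear in $b_{\xi^*}$ are non-resonant. Let $r_\xi$ be given by Lemma \ref{lemma_normal}, applied to all non-resonant terms in the resulting equation for $(\pa_t-i\xi_0)b_\xi$, and put $b=b_\xi-r_\xi$. Since $\bar\nabla^\mu\xi_\mu=\bar g^{00}\pa_t\xi_0-\bar\Ga^\mu\xi_\mu$, we obtain
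\begin{multline}
\Big(\xi^\mu\bar\nabla_\mu+\frac12(\bar\nabla^\mu\xi_\mu)-i\xi^0\xi_0\Big)b_{\al\be}\\
=\xi_{(\al}(Zb)_{\be)}-\frac i{4t}\sum_{\xi'+\xi''=\xi}\langle b_{\xi'},b_{\xi''}\rangle\xi'_\al\xi''_\be+\cO(t^{-2}).
\label{transport}
\end{multline}

The first two terms on the right have the form $\xi_{(\al}X_{\be)}$ with $X=\cO(t^{-1})$. Let $b^\dagger$ be the complex conjugate of $b$. By Lemmas \ref{lemma_algebra}(i) and \ref{lemma_polarization}, the product of the right side with $b^\dagger$ under $\langle\cdot,\cdot\rangle$ is $\de\,\cO(t^{-2})$. Twice the real part of the product of the left side with $b^\dagger$ is
\[
\bar\nabla_\mu\big(\langle b,b^\dagger\rangle\xi^\mu\big)=(N\sa^3)^{-1}\pa_t\big(N\sa^3\xi^0\langle b,b^\dagger\rangle\big).
\]
Integrating from $t$ to $\mc T$ gives $\mc N_k(t)-\mc N_k(\mc T)=\de\,\cO(t^{-1})$. By Lemma \ref{lemma_algebra}(iii), the negative part of $\mc N_k(\mc T)$ is $\de\,\cO(\mc T^{-1})$. So \eqref{conservation} holds with $n_k=\max\{\mc N_k(\mc T),0\}$. Taking $t=1$ gives the bound on $n_k$.

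The numbers $\mc N_k$ do not control the pure gauge part of $b$. For this part we use $\fd>0$. Let $q_\be=b_{0\be}$ and $A_\xi=|k|_\ga|b_\xi|$. Assumption \ref{bootstrap} gives $\sum_\xi A_\xi\les\de_1$. In frame components,
\[
\frac1{\xi^0}\xi_{(0}(Zb)_{\be)}=-\frac\fd t\Big(q_\be+\frac{\xi_\be}{\xi_0}q_0\Big)+O\Big(\frac{\de_1}t|b|\Big).
\]
When $|\xi_0|=|k|_\ga$, the map $q\mapsto q+\xi q_0/\xi_0$ has Hermitian part at least $\frac12$. In general $|\xi_0|/|k|_\ga=1+O(\de_1)$. The Christoffel symbols of $\bar g$ are $O(\de_1/t)$. Hence \eqref{transport} implies
\[
\pa_t(|k|_\ga|q|)\le-\frac\fd{2t}|k|_\ga|q|+\frac Ct\Big(\de_1A_\xi+\sum_{\xi'+\xi''=\xi}A_{\xi'}A_{\xi''}\Big)+\cO(t^{-2}).
\]
Summing over $\xi$ and integrating, we get $\sum_\xi|k|_\ga|q|\les\de+\de_1^2\les\de$. Finally, by Lemmas \ref{lemma_algebra}(iii) and \ref{lemma_polarization}, for $\xi^0>0$,
\[
A_\xi=A_{-\xi}\les(|k|_\ga|\mc N_k|)^{1/2}+|k|_\ga|q|+\de|k|^{-11}.
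\]
Since $t\norm{\pa\wt g}_\WA\les\sum_\xi A_\xi+\norm{\wt g}_\WA$, this proves \eqref{Wiener}.
\end{proof}

\subsection{The averaged equations}

We call a function of $t$ negligible, and denote it by $\mc R$, if it has the form $t\pa_tr+r_1$ with $r,r_1=O(\de t^{-1/2})$. This class is preserved under multiplication by functions $c$ with $|c|+t|\pa_tc|\les1$.

Average \eqref{expansion} and multiply by $t^2$. We apply Lemma \ref{lemma_normal} and \eqref{resonant} with $\xi=0$, and then use \eqref{identity} for $\bar g$. The terms containing $\mc D[\bar g]$ are negligible by \eqref{mean_gauge}. In view of \eqref{conservation}, we arrive at
\begin{equation}
2t^2\Ric(t^2\bar g)=2T[\bar g,\bar U]+\sum_{k\in\KK}\frac{n_k\,\xi\otimes\xi}{\sa^3|k|_\ga}+\mc R
\label{averaged}
\end{equation}
in frame components, where $\xi$ is as in \eqref{number}.

We first express the fluid terms through conserved quantities. Let $\zeta=\bar\phi+\log\sa$. For homogeneous fields, the parts of $A$, $Q$, and $\sigma$ that are linear in the perturbation are $3\chi\pa_t\zeta$, $\la\pa_t\bar v$, and $\Theta^\circ/t$. Here $\circ$ denotes the trace-free part, and $\chi$, $\la$ are evaluated at $\theta=1$. The nonlinear terms in \eqref{fluid} are $O(\de_1^2t^{-3/4})$. Thus \eqref{fluid} and \eqref{basic} give
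\[
3\chi\pa_t^2\zeta+12\pa_t\zeta=O(\de t^{-3/4}),\qquad\la\pa_t^2\bar v+4\pa_t\bar v=O(\de t^{-3/4}).
\]
Consequently,
\begin{equation}
|\pa_t\zeta|+|\pa_t\bar v|\les\de t^{-3/4},\qquad T^{(1)}[\bar g,\bar U]=-\eta_0\Theta^\circ/t+O(\de t^{-3/4}),
\label{viscous}
\end{equation}
where $\Theta^\circ$ is regarded as a tensor with only spatial components.

Equation \eqref{fluid} implies the balance laws for entropy and momentum,
\begin{gather*}
\nabla_\mu\Big(\theta^3u^\mu-\frac{u_\nu}{4\theta}T^{(1)\mu\nu}\Big)=-\frac14T^{(1)\mu\nu}\nabla_\mu\frac{u_\nu}\theta,\\
\pa_\mu\big(\sqrt{-\det g}\,T^\mu_i\big)=\frac12\sqrt{-\det g}\,T^{\mu\nu}\pa_ig_{\mu\nu},
\end{gather*}
in which indices are moved with $g$. The right side of the first is $O(\de_1^2t^{-3/2})$. The average of the right side of the second is $\cO(t^{-2})$, because $\pa_ig$ has zero average. Let $\mc S$ and $J_i$ be the averages at time $\mc T$ of the entropy and momentum densities, both including the factor $\sqrt{-\det g}$. Then $\mc S=1+O(\de)$, and the coordinate components $J_i$ are $O(\de)$. At time $t$, the two averages differ from $\mc S$ and $J$ by $O(\de t^{-1/2})$.

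Let $L_0=\sa L$, so that $\det L_0=1$. Evaluating the two densities with \eqref{basic} and \eqref{viscous}, and applying the inverse function theorem, we find
\begin{equation}
(e^\zeta,\bar v)=(\vartheta,\mathsf v)+O(\de t^{-1/2}),
\label{fluid_means}
\end{equation}
where $(\vartheta,\mathsf v)$ is the solution near $(1,0)$ of
\[
\vartheta^3W=\mc S,\qquad4\vartheta^4W\mathsf v=L_0J,\qquad W=(1+|\mathsf v|^2)^{1/2}.
\]
In particular $|L_0J|\les\de_1$ and $\vartheta=1+O(\de)$. Define $\Phi:[0,\infty)\to[0,\infty)$ in terms of the parameter $W\ge1$ by
\begin{equation}
x=16\mc S^{8/3}W^{-2/3}(W^2-1),\qquad\Phi(x)=2\mc S^{4/3}\big(W^{-4/3}(4W^2-1)-3\big).
\label{Phi}
\end{equation}
Then $\Phi'(x)=\frac14\mc S^{-4/3}W^{-2/3}$, and $8\vartheta^4\mathsf v\otimes\mathsf v=2\Phi'(|L_0J|^2)L_0J\otimes L_0J$. We introduce
\begin{align*}
E&=\sum_kn_k|L_0k|+\Phi(|L_0J|^2),\\
\sP&=\sum_kn_k\frac{L_0k\otimes L_0k}{|L_0k|}+2\Phi'(|L_0J|^2)\,L_0J\otimes L_0J .
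\end{align*}
The function $E$ is \eqref{energy} evaluated at $\sa^{-2}\ga$. The matrix $\sP$ is non-negative, and $E\le\tr\sP\les E\les\de_1^2$.

We turn to the left side of \eqref{averaged}. A homogeneous shift can be removed by a time-dependent translation, which does not affect $\Ric_{ij}$. So the standard formulas for Bianchi I metrics apply:
\begin{equation}
\bar g^{0\al}\Ric(t^2\bar g)_{\al i}=0,\qquad
2t^2\ga^{il}\Ric(t^2\bar g)_{lj}=\frac1{N\sa^3}\pa_t\Big(\frac{t\sa^3}N\big(2\de^i_j+t\ga^{il}\pa_t\ga_{lj}\big)\Big).
\label{BianchiI}
\end{equation}
In frame components, the second formula holds with $2I+\Theta$ in the inner parentheses, because the motion of the frame contributes only a commutator with $\Theta$. Define a scalar $H$, a trace-free matrix $\Xi$, and a new time $\tau$ by
\[
2I+\Theta=N\sa^{-2}(2HI+\Xi),\qquad d\tau=N\sa^{-2}\frac{dt}t,\qquad\tau(1)=0 .
\]
A dot will denote $d/d\tau$. By \eqref{frame}, $H$ is the derivative of $\log(t\sa)$ with respect to $\tau$, and
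\begin{equation}
\dot L_0=-\tfrac12\Xi L_0,\qquad\dot E=-\tfrac12\tr(\Xi\sP),\qquad|\dot\sP|\les|\Xi|E .
\label{kinematics}
\end{equation}

\begin{proposition}\label{prop_means}
On $[1,\mc T]$ we have
\begin{equation}
\dot H+H^2=\vartheta^4+\tfrac16\tr\sP+\mc R,\qquad\dot\Xi+H\Xi=\sP^\circ+\mc R .
\label{Newton}
\end{equation}
Moreover, $\bar g^{0i}$ and $t\pa_t\bar g^{0i}$ are $\cO(t^{-1})$, and
\[
|H-1|+|\Xi|+|\sa-1|+|N-1|+|\bar\phi|+t|\pa_t\bar g|+t^{3/4}|\pa_t\bar U|\les\de .
\]
\end{proposition}

\begin{proof}
Multiply the spatial part of \eqref{averaged} by $\sa^4$. By \eqref{BianchiI}, the left side becomes $(\frac d{d\tau}+H)(2HI+\Xi)$. By \eqref{viscous} and \eqref{fluid_means}, the right side becomes $2\vartheta^4I+\sP+\mc R$, plus a trace-free term of size $O(|\Xi|/t)$. We know that $H=1+O(\de_1)$, $\vartheta=1+O(\de)$, and $\sP=O(\de_1^2)$. Gr\"onwall's inequality gives $|H-1|+|\Xi|\les\de$. The additional term is therefore negligible, which proves \eqref{Newton}.

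For the lapse and the shift we use \eqref{mean_gauge}, together with $\bar\Ga^\al=-(N\sa^3)^{-1}\pa_t(N\sa^3\bar g^{0\al})$. The spatial components read
\[
\pa_t\big(t^{2+2\fd}N\sa^3\bar g^{0i}\big)=t^{2+2\fd}\cO(t^{-2}),
\]
and the claims about $\bar g^{0i}$ follow. The time component and the definition of $H$ give
\begin{equation}
\begin{aligned}
t\pa_t\log\sa&=HN\sa^{-2}-1,\\
t\pa_t\log N&=3(HN\sa^{-2}-1)-2(1+\fd)(N^2-1)+\cO(t^{-1}).
\end{aligned}
\label{lapse}
\end{equation}
For $H=1$, the linearization in $(\log\sa,\log N)$ at the origin has the matrix $\left(\begin{smallmatrix}-2&1\\-6&-1-4\fd\end{smallmatrix}\right)$. Its trace is negative and its determinant is positive. The remaining terms are $O(\de+\de_1^2)$. Hence $\log\sa$, $\log N$, and their $t\pa_t$ derivatives are $O(\de)$. The other bounds follow from \eqref{viscous} and \eqref{fluid_means}.
\end{proof}

\subsection{The drift of the mean metric}

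It remains to estimate $\bar v$ and the sum in \eqref{Wiener}. Both involve $L_0$, for which no uniform bound holds. Let $\varsigma\le1$ be the smallest singular value of $L_0$. Since $\det L_0=1$, the largest one is at most $\varsigma^{-2}$.

\begin{proposition}\label{prop_drift}
On $[1,\mc T]$ we have $E\les\de^2\varsigma$.
\end{proposition}

\begin{proof}
Write the negligible term in the equation for $\Xi$ as $\dot r+O(\de t^{-1/2})$, with $r=O(\de t^{-1/2})$. By \eqref{kinematics} and Proposition \ref{prop_means}, the matrix $\Xi_1=\Xi-r-\sP^\circ$ satisfies
\[
\dot\Xi_1+\Xi_1=O\big(\de|\Xi_1|+\de E+\de t^{-1/2}\big).
\]
We have $|\dot E|\les\de E$ and $d\tau/d\log t=1+O(\de)$. Integration therefore gives
\begin{equation}
\Xi=\sP^\circ+O(\de E+\de t^{-1/2}).
\label{slaving}
\end{equation}

The function $\varsigma$ is locally Lipschitz. At a time where it is differentiable, choose a unit vector $z$ with $L_0L_0^Tz=\varsigma^2z$. Then $\dot\varsigma/\varsigma=-\frac12\Xi(z,z)$. Since $|L_0^Tz|=\varsigma$, there is a constant $C_1$ such that
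\[
\sP(z,z)\le\sum_kn_k|k\cdot L_0^Tz|+|J\cdot L_0^Tz|^2\le C_1\de^2\varsigma .
\]
Suppose that $E>6C_1\de^2\varsigma$ at this time. Then $\sP^\circ(z,z)\le E/6-E/3=-E/6$. By \eqref{kinematics} and \eqref{slaving},
\[
\frac d{d\tau}\log\frac E\varsigma=-\frac{\tr(\Xi\sP)}{2E}+\frac12\Xi(z,z)
\le-\frac{|\sP^\circ|^2}{2E}-\frac E{12}+C\de E+C\de t^{-1/2}\le C\de t^{-1/2}.
\]
The right side is integrable in $\tau$, and $E/\varsigma\les\de^2$ at $t=1$. The proposition follows.
\end{proof}

\subsection{Global existence and completeness}

Proposition \ref{prop_drift} gives $|L_0J|^2\les E\les\de^2$. Hence $|\bar v|\les\de$ by \eqref{fluid_means}. Next, $n_k|L_0k|$ is bounded both by $E$ and by $n_k|k|\varsigma^{-2}$. Therefore
\[
n_k|L_0k|\le E^{2/3}\big(n_k|k|\varsigma^{-2}\big)^{1/3}\les\de^{4/3}(n_k|k|)^{1/3}\les\de^2|k|^{-7},
\]
and the powers of $\varsigma$ have canceled. As $\sum_k|k|^{-7/2}<\infty$, estimate \eqref{Wiener} gives $t\norm{\pa\wt g}_\WA\les\de$.

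Together with Propositions \ref{prop_energy} and \ref{prop_means}, this improves Assumption \ref{bootstrap} to the bound $C\de$. By continuity and the continuation criterion in Theorem \ref{thm_local}, the solution exists for all $t\ge1$ and satisfies parts 2) and 3) of Theorem \ref{thm_global}. The level sets of $t$ are compact space-like Cauchy surfaces.

Finally, consider a future-inextendible causal geodesic of $\mathbf g$, with momentum covector $p$ and mass $m\ge0$. Along it $t\to\infty$. If $\underline p$ is the spatial part of $p$, the mass shell relation gives $|p|\les|\underline p|+mt$, and $g^{0\al}p_\al$ is comparable to $|p|$. By Hamilton's equations and the bound $|\pa g|\les\de/t$,
\[
\frac{d|\underline p|}{dt}\les\frac\de t\big(|\underline p|+mt\big).
\]
Thus $|p|=O(t)$ along the geodesic. The derivative of $t$ with respect to the affine parameter is $t^{-2}g^{0\al}p_\al=O(t^{-1})$, so the affine parameter is unbounded. This completes the proof of Theorem \ref{thm_global}.

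\section{Proof of Theorem \ref{thm_asymptotics}}

All the estimates above are uniform in $\mc T$. So $\mc N_k(t)$ and the averaged entropy and momentum converge as $t\to\infty$. From now on $n_k$, $\mc S$, and $J$ denote their limits, and the previous formulas hold on $[1,\infty)$.

Take the mixed $({}^0_i)$ coordinate components of \eqref{averaged} and multiply them by $N\sa^3$. By \eqref{BianchiI}, the constant $2J+\sum n_kk$ has the form $t\pa_tr+r_1$ with $r,r_1=O(t^{-1/3})$. Dividing by $t$ and integrating, we see that it vanishes. Hence
\[
J=-\frac12\sum_kn_kk\in\mc V,\qquad|L_0J|\le E .
\]

With $r$ as in the proof of Proposition \ref{prop_drift}, equations \eqref{kinematics} and \eqref{Newton} give
\[
\frac d{d\tau}\big(|\Xi-r|^2+4E\big)=-2H|\Xi-r|^2+O(t^{-1/2}).
\]
So $\Xi-r$ is square integrable in $\tau$. Its derivative is bounded, and therefore $\Xi\to0$ and $\dot\sP\to0$. Integrating the equation for $\Xi$ over $[\tau,\tau+1]$, we also obtain $\sP^\circ\to0$.

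\subsection{The case $d=3$}

The flat metrics of determinant one form the symmetric space $SL(3)/SO(3)$. Its geodesics are given by $L_0(z)=e^{-zY/2}L_0$, with $Y$ symmetric and trace-free. Along a geodesic, $|L_0(z)k|^2$ is a non-negative combination of exponentials. Hence $\log|L_0(z)k|$ is convex, and direct differentiation gives
\[
\frac{d^2}{dz^2}|L_0(z)k|\ge\frac{|YL_0(z)k|^2}{4|L_0(z)k|}.
\]
By \eqref{Phi}, $x\Phi'(x)=4\mc S^{4/3}W^{-4/3}(W^2-1)$ is increasing. So $\Phi$ is an increasing convex function of $\log x$, and $\Phi(|L_0(z)J|^2)$ is convex too.

If $d=3$, it follows that $E$ is strictly convex along geodesics. It is also proper, since it bounds a positive multiple of $|L_0|$. It therefore has exactly one critical point, which is its minimum. By \eqref{kinematics}, the critical point is characterized by $\sP^\circ=0$.

Along the solution $E$ is bounded, so $\sa^{-2}\ga$ stays in a compact set. Since $\sP^\circ\to0$, it converges to the minimizer. As $\mc N_k\to n_k>0$ for some $k$, formula \eqref{number} shows that $t\pa g$ does not tend to zero.

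\subsection{The cases $d=1$ and $d=2$}

Here constants may depend on the solution. The range of $\sP$ is $L_0\mc V$, so
\begin{equation}
|\sP^\circ|^2\ge\Big(\frac1d-\frac13\Big)(\tr\sP)^2\ge\frac{E^2}6 .
\label{rank}
\end{equation}
By \eqref{slaving}, the quotient $\dot E/E$ lies between $-CE$ and $-cE$, up to an integrable error $O(t^{-1/2})$. Thus $E\asymp1/\tau$.

It follows that $\Xi=O(\tau^{-1})$ and $\dot\sP=O(\tau^{-2})$. The first equation in \eqref{Newton} gives $H=H_\infty+O(\tau^{-1})$, with $H_\infty=\mc S^{2/3}$. The second equation then gives
\[
\Xi=H_\infty^{-1}\sP^\circ+O(\tau^{-2}).
\]
Let $\Delta$ be the geometric mean of the $d$ singular values of $L_0|_{\mc V}$. By \eqref{kinematics}, \eqref{rank}, and $\tr\sP\ge E$,
\[
\frac{\dot\Delta}\Delta=-\frac1{2d}\tr\big(\Xi|_{L_0\mc V}\big)=-\Big(\frac1d-\frac13\Big)\frac{\tr\sP}{2H_\infty}+O(\tau^{-2}),\qquad
\frac{\dot E}E\le\frac{\dot\Delta}\Delta+O(\tau^{-2}).
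\]
Hence $E\les\Delta$. On the other hand, the largest singular value of $L_0|_{\mc V}$ is $\les E$, because the $k$ with $n_k>0$ span $\mc V$. So all these singular values are $\asymp1/\tau$.

Now let $X\ne0$ be annihilated by $\mc V$. The vector $X_0=L_0^{-T}X$ is orthogonal to $L_0\mc V$, and $\dot X_0=\frac12\Xi X_0$. Therefore
\[
\frac d{d\tau}\log|X_0|=-\frac{\tr\sP}{6H_\infty}+O(\tau^{-2})=\frac d{3-d}\,\frac{\dot\Delta}\Delta+O(\tau^{-2}).
\]
Since $|X|_\ga=\sa|X_0|$ and $\tau\asymp\log t$, both rates in part 2) follow.

\subsection{The case $d=0$ and the volume}

If $d=0$, then $E=0$, and $\Xi=O(\de t^{-1/2})$ by \eqref{slaving}. So $L_0$ converges to a matrix $I+O(\de)$.

In each of the cases, $\vartheta^4+\frac16\tr\sP$ has a limit. By \eqref{Newton}, $H$ tends to its square root $H_\infty$. The system \eqref{lapse} with $H=H_\infty$ has the asymptotically stable equilibrium $(\sa,N)=(H_\infty^{1/2},1)$. Our solution stays $O(\de)$-close to it, and the error terms tend to zero. Hence $(\sa,N)$ converges to this equilibrium. It follows that $\det\ga$ converges and that $\Theta\to0$. The shift and $\wt g$ tend to zero by Propositions \ref{prop_energy} and \ref{prop_means}. This completes the proof of Theorem \ref{thm_asymptotics}.

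\section{Proof of Theorem \ref{thm_instability}}

For fixed $t$, the numbers $\mc N_k(t)$ and the averaged entropy depend continuously on the data. Their convergence as $t\to\infty$ is uniform in the data, so $n_k$ and $\mc S$ are continuous too. Hence the condition $d=3$ is open. By the uniform decay of $n_k$, the function \eqref{energy} depends continuously on the data, locally uniformly in $\ga$. It is convex with a unique minimizer when $d=3$, so the minimizer is continuous as well.

We next construct data with approximately prescribed $n_k$. Let $k_1,\dots,k_m\in\KK$ be pairwise non-proportional. For each $j$, let $h_j\ne0$ be a real symmetric trace-free matrix with $h_jk_j=0$. For $c$ in a bounded subset of $\RR^m$ and small $\varrho>0$, put
\begin{gather*}
g_0=\se+\varrho\sum_jc_jh_j\cos(k_j\cdot x),\qquad K=g_0,\\
\ep_0=3,\qquad\ep_1=-12+\frac{2R_{g_0}}{a_1\eta_0},\qquad v_0=v_1=0 .
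\end{gather*}
For these data $Q=0$ and $A=\frac14a_1\eta_0(\ep_1+12)=\frac12R_{g_0}$, so the constraints hold. Also $\de\les\varrho$ and $R_{g_0}=O(\varrho^2)$.

On bounded time intervals, the solution agrees with the solution of the linearized reduced system up to $O(\varrho^2)$ in $H^s\times H^{s-1}$. The linearized solution has $U=0$ and the purely spatial metric perturbation $\varrho\sum_jc_jf_j(t)h_j\cos(k_j\cdot x)$, where
\[
f_j''+\Big(\frac2t+\frac{2\eta_0}{t^2}\Big)f_j'+|k_j|^2f_j=0,\qquad f_j(1)=1,\quad f_j'(1)=0 .
\]
The function $F_j=tf_j$ solves $F_j''+|k_j|^2F_j=-2\eta_0t^{-2}(F_j'-F_j/t)$. The logarithmic derivative of $(F_j')^2+|k_j|^2F_j^2$ is thus $O(t^{-2})$, and this quantity has a positive limit. In \eqref{conservation} we now take $t$ large first, and then $\varrho$ small. We find constants $m_j>0$ such that, uniformly in $c$,
\begin{equation}
\varrho^{-2}n_{\pm k_j}\to m_jc_j^2,\qquad\varrho^{-2}n_k\to0\ \text{ for all other }k,\qquad\text{as }\varrho\to0 .
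\label{prescribed}
\end{equation}
Since $n_k\les\varrho^2|k|^{-22}$ and $J=O(\varrho^2)$, it follows that $\varrho^{-2}E(\ga)\to2\sum_jm_jc_j^2|k_j|_\ga$, locally uniformly in $\ga$.

Take first $m\in\{1,2\}$ and $c_j=1$. By uniqueness, the solution is invariant under the translations annihilated by the $k_j$. So $\mc V$ is contained in their span, and \eqref{prescribed} shows that $d=m$ for small $\varrho$.

Now let $\ga_*$ be given. The directions of $\KK$ are dense. Hence the convex cone generated by the tensors $k\otimes k$, $k\in\KK$, is dense in the cone of non-negative symmetric tensors, and so it contains all positive definite ones. Choose a simplex of positive definite tensors with $\ga_*$ in its interior, and use barycentric coordinates. We obtain $k_1,\dots,k_m$ as above and continuous weights $\mathsf w_j\ge0$ such that
\[
\ga'=\sum_j\mathsf w_j(\ga')\,k_j\otimes k_j
\]
for all $\ga'$ in a closed ball $B\subset SL(3)/SO(3)$ centered at $\ga_*$.

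For $\ga'\in B$, define $c_j\ge0$ by $2m_jc_j^2=\mathsf w_j(\ga')|k_j|_{\ga'}$. The $k_j$ with $c_j>0$ span $\RR^3$, so $d=3$ for small $\varrho$, uniformly on $B$. For the limiting function $\ga\mapsto2\sum_jm_jc_j^2|k_j|_\ga$, the matrix $\sP$ at $\ga=\ga'$ is the identity. Thus $\ga'$ is the unique minimizer of this function.

Let $\Psi_\varrho(\ga')$ be the limit shape of the corresponding solution. The map $\Psi_\varrho$ is continuous on $B$. By convexity, it converges uniformly to the identity as $\varrho\to0$. By Brouwer's fixed point theorem, it takes the value $\ga_*$ for every sufficiently small $\varrho$. The data converge in $C^\infty$ to the FLRW data as $\varrho\to0$, and Theorem \ref{thm_instability} is proved.

\appendix

\section{Tools for hyperbolic systems}\label{app_tools}

We use the following form of the local theory for symmetrizable systems; see \cite[Chapter 7]{Met} and \cite[Chapter 16]{TayME}.

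\begin{theorem}\label{thm_local}
Consider $\pa_tV+A^j(t,V)\pa_jV=F(t,V)$ on $\TT^3$, with coefficients smooth for $V$ in an open set $\mc U$. Suppose that for $k\ne0$ the matrix $A^jk_j$ is diagonalizable, with real eigenvalues of constant multiplicity. Then smooth data with values in $\mc U$ launch a unique smooth solution. It can be continued as long as it stays bounded in $C^1$ and takes values in a compact subset of $\mc U$. For $s>5/2$, solutions depend continuously on their data in $H^s$. Data that are $\de$-close in $H^s$ to a constant solution remain $O(\de)$-close to it on any fixed time interval, if $\de$ is small.
\end{theorem}

On every flat torus, the inequalities
\[
\norm{D^jF}_{L^{2m/j}}\le C_m\norm F_{L^\infty}^{1-j/m}\norm{D^mF}^{j/m},\qquad0<j<m,
\]
hold with constants that do not depend on the torus \cite[Section 12]{Ham}. By H\"older's inequality they imply
\begin{equation}
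\begin{gathered}
\norm{D^iF\,D^jF'}\les\norm F_{L^\infty}\norm{D^{i+j}F'}+\norm{D^{i+j}F}\,\norm{F'}_{L^\infty},\\
\norm{D^ma(y)}\les\norm{D^my}
\end{gathered}
\label{Moser}
\end{equation}
for $m\ge1$, smooth $a$, and small $\norm y_{L^\infty}$. These estimates are therefore uniform in $\ga$.

Let $a(y,\omega)=\sum_Iy^Ia_I(\omega)$ be a matrix symbol that is analytic near $y=0$, in the sense that $\norm{a_I}_{C^1(S^2)}\le C^{1+|I|}$. We set $\Op(a)=\sum_Iy^Ia_I(D)$, where $a_I(D)$ is the multiplier $a_I(Lk/|Lk|)$. For $k=0$ we use an arbitrary fixed direction.

\begin{lemma}\label{lemma_calculus}
Under Assumption \ref{bootstrap}, the operators $\Op(a)-a(0,D)$ and $\pa_t\Op(a)$ have norm $O(\de_1)$ on $L^2$. Consider a product of operators $\Op(a_j)$, of their adjoints, and of one factor $|D|$ in any position. It differs from $\Op(a)|D|$ by an operator of norm $O(\de_1)$, where $a$ is the corresponding product of the matrices $a_j$ and $a_j^*$.
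\end{lemma}

\begin{proof}
The first assertion follows from $|y|+|\pa y|+|\Theta|\les\de_1$. If $m$ is homogeneous of degree zero, then $|m(k)-m(l)|\,|l|\les\norm m_{C^1(S^2)}|k-l|$ for all $k,l\in\RR^3$. By Young's inequality, for a scalar function $F$, the operators $[m(D),F]|D|$ and $[|D|,F]$ have norms $\les\norm m_{C^1}\norm{DF}_\WA$ and $\les\norm{DF}_\WA$. These two commutators allow us to move all the functions $y^I$ to the left. The errors can be summed, since $\norm{D(y^I)}_\WA\les|I|\de_1^{|I|}$.
\end{proof}

\section{Derivation of the reduced equations}\label{app_derivation}

Let $\ell=\log\sqrt{-\det g}$. We have
\[
\Ric_{\al\be}=\pa_\mu\Ga^\mu_{\al\be}+\Ga^\mu_{\al\be}\pa_\mu\ell-\pa_\al\pa_\be\ell-\Ga^\mu_{\al\nu}\Ga^\nu_{\be\mu},\qquad\Ga_\be=g^{\mu\nu}\pa_\mu g_{\nu\be}-\pa_\be\ell .
\]
Eliminating $\ell$ gives $\Ric(g)=-\frac12g^{\mu\nu}\pa_\mu\pa_\nu g+\frac12\mc L_\Ga g+\mc Q(\pa g,\pa g)$, where
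\begin{equation}
\mc Q(\pa g,\pa g)_{\al\be}=-\frac12\big(\pa_\al g^{\mu\nu}\pa_\mu g_{\nu\be}+\pa_\be g^{\mu\nu}\pa_\mu g_{\nu\al}\big)-\Ga^\mu_{\al\nu}\Ga^\nu_{\be\mu}.
\label{Q}
\end{equation}
Since $\Box_gt=-\Ga^0$, the conformal transformation law reads
\[
\Ric(t^2g)=\Ric(g)-\frac2t\nabla^2t+\frac{\Ga^0}tg+\frac{4\,dt^2-g^{00}g}{t^2}.
\]
Substitute $\Ga=\mc D+2(1+\fd)w/t$. Because $w=\nabla t+\pa_t$, we have $\mc L_wg=2\nabla^2t+\pa_tg$. We obtain \eqref{identity} with
\[
G(g)_{\al\be}=4\de^0_\al\de^0_\be-g^{00}g_{\al\be}+2(1+\fd)\big(w^0g_{\al\be}-\de^0_{(\al}w_{\be)}\big).
\]

\begin{lemma}\label{lemma_linearization}
With $Z$ as in \eqref{psi},
\[
(\mc P'[\bar g]f)_{\al\be}=-\bar\nabla^\mu\bar\nabla_\mu f_{\al\be}-\Big(\frac2t\bar g^{0\mu}+\mc D^\mu[\bar g]\Big)\pa_\mu f_{\al\be}+2\pa_{(\al}(Zf)_{\be)},
\]
up to undifferentiated terms in $f$ with coefficients $O(|\pa^2\bar g|+|\pa\bar g|^2+t^{-2})$.
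\end{lemma}

\begin{proof}
We have $\mc P[g]=2\Ric(g)-\mc L_\Ga g+\frac2t\pa_tg+\frac{2\fd}t\mc L_wg$. Let $C_\be=\bar\nabla^\mu f_{\mu\be}-\frac12\bar\nabla_\be\tr f$. The variation of $2\Ric$ is $-\bar\nabla^\mu\bar\nabla_\mu f+\mc L_C\bar g$, plus curvature times $f$. The variations of $\Ga^\be$ and $w^\be$ are $C^\be-f^{\mu\nu}\bar\Ga^\be_{\mu\nu}$ and $-f^{0\be}$. Thus $C$ cancels, and the remaining Lie derivatives of $\bar g$ add up to $\mc L_{Zf}\bar g$. The remaining derivatives of $f$ are taken along the vector
\[
-\Ga^\mu[\bar g]+\frac2t\de_0^\mu+\frac{2\fd}tw^\mu[\bar g]=-\frac2t\bar g^{0\mu}-\mc D^\mu[\bar g].\qedhere
\]
\end{proof}

\begin{lemma}\label{lemma_algebra}
Let $\xi\ne0$ be $\bar g$-null, and write $\fc=\fc_\xi$.

(i) For every $X$ and $b$, we have $\langle\xi_{(\al}X_{\be)},b\rangle=X^\be\fc(b)_\be$ and $\fc(\xi_{(\al}X_{\be)})=0$.

(ii) We have $b^{\mu\nu}\xi_\mu\xi_\nu=\xi^\be\fc(b)_\be$ and
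\[
\mc Q(\xi\otimes b,\xi\otimes b')=-\tfrac14\langle b,b'\rangle\,\xi\otimes\xi+O\big(|\xi||\fc(b)||b'|+|\xi||\fc(b')||b|\big).
\]

(iii) Let $b^\dagger$ be the complex conjugate of $b$, and let $\mathsf r=|b||\fc(b)|/|\xi|$. Then
\[
\langle b,b^\dagger\rangle\ge-C\mathsf r,\qquad|b|^2\les|\langle b,b^\dagger\rangle|+|b(\pa_t,\cdot)|^2+\mathsf r .
\]
\end{lemma}

\begin{proof}
Part (i) and the first formula in (ii) are immediate. The map $\fc/|\xi|$ is onto, with a uniformly bounded right inverse. So for the second formula we may assume that $\fc(b)=\fc(b')=0$, and by polarization that $b=b'$. Put $p=\frac12\tr b$, so that $\xi^\mu b_{\mu\be}=p\xi_\be$. Substituting $\pa g=\xi\otimes b$, the first term of \eqref{Q} equals $p^2\xi_\al\xi_\be$. Also $2\Ga^\mu_{\al\nu}=\xi_\al b^\mu_\nu+(\xi_\nu b^\mu_\al-\xi^\mu b_{\al\nu})$, where the expression in parentheses is antisymmetric in $\mu,\nu$. Hence
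\[
4\Ga^\mu_{\al\nu}\Ga^\nu_{\be\mu}=(b^{\mu\nu}b_{\mu\nu}+2p^2)\xi_\al\xi_\be ,
\]
and (ii) follows.

For (iii), let $n=\pa_t+O(\de_1)$ be the unit normal for $\bar g$. Write $b=b^\flat+\xi_{(\al}X_{\be)}$ with $b^\flat(n,\cdot)=0$. This determines $X$, and $|\xi||X|\les|b(n,\cdot)|$. By (i), $\fc(b^\flat)=\fc(b)$. Contracting this identity with $n$ gives $|\tr b^\flat|\les|\fc(b)|/|\xi|$. Using (i) again, $\langle b,b^\dagger\rangle=|b^\flat|_\ga^2+O(\mathsf r)$. Both claims follow.
\end{proof}

\section{The characteristic determinant}\label{app_determinant}

Here we prove Lemma \ref{lemma_fluid}. The coefficients $\eta,\chi,\la$ are evaluated at $\theta=1$. At $y=0$, the frozen fluid equations are
\begin{gather*}
(4+\chi\pa_t)(3\pa_t\phi+\dive v)+\la\dive(\pa_tv+\nabla\phi)=0,\\
(4+\la\pa_t)(\pa_tv+\nabla\phi)+\frac\chi3\nabla(3\pa_t\phi+\dive v)-\eta\Big(\Delta v+\frac13\nabla\dive v\Big)=0 .
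\end{gather*}
Consider solutions proportional to $e^{zt+ik\cdot x}$, and let $r=|k|$. The system splits orthogonally into a transverse and a longitudinal part. The two transverse components of $v$ each give
\begin{equation}
\la z^2+4z+\eta r^2=0 .
\label{transverse}
\end{equation}
The longitudinal part has the determinant
\begin{align}
P(z,r)&=(3\chi z^2+12z-\la r^2)\Big(\la z^2+4z+\frac{4\eta-\chi}3r^2\Big)+r^2\big(4+(\chi+\la)z\big)^2\nonumber\\
&=r^4p(-z^2/r^2)+12(\chi+\la)z(z^2+c_*^2r^2)+16(3z^2+r^2),
\label{longitudinal}
\end{align}
where
\[
3p(x)=\chi\la(3x-1)^2-4\eta(3\chi x+\la),\qquad c_*^2=\frac13+\frac{4\eta}{3(\chi+\la)} .
\]
By \eqref{range}, we have $\frac13<c_*^2<1$ and
\begin{gather*}
3p(0)=\la(\chi-4\eta)>0,\qquad3p(1)=4(\chi\la-3\chi\eta-\la\eta)>0,\\
3p(c_*^2)=-4\eta(\chi+\la)-\frac{16\eta^2\chi^2}{(\chi+\la)^2}<0 .
\end{gather*}
So $p$ has roots $c_\pm^2$ with $0<c_-<c_*<c_+<1$. The transverse speed $c_\perp=(\eta/\la)^{1/2}$ also lies in $(0,1)$.

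\emph{Proof of (i).} At a general state, we compute the principal symbol in an orthonormal rest frame of $u$. By \eqref{coefficients}, it equals the symbol at $y=0$ times $\theta^3$. Its characteristic set therefore consists of the cones $(u^\mu\xi_\mu)^2=c^2\pi^{\mu\nu}\xi_\mu\xi_\nu$, with $c$ in the list $(c_+,c_-,c_\perp,c_\perp)$. On each cone, the dimension of the kernel is the number of occurrences of $c$ in this list, and the list does not depend on the state. For small $y$, each cone gives two simple real roots $\xi_0$. We obtain eight independent eigenvectors of $\mc A_1$, with constant multiplicities.

\emph{Proof of (ii).} As $r\to\infty$, the roots of \eqref{transverse} are $\pm ic_\perp r-2/\la+O(r^{-1})$. Those of \eqref{longitudinal} are
\[
z=\pm icr+\frac{6(\chi+\la)(c_*^2-c^2)}{p'(c^2)}+O(r^{-1}),\qquad c\in\{c_-,c_+\}.
\]
The constant terms are negative, since $p'(c_-^2)<0<p'(c_+^2)$. By first-order perturbation theory, $\Pi_j\mc A_0\Pi_j$ acts as multiplication by the corresponding constant term on the transverse and on the longitudinal part of the range of $\Pi_j$. These two parts are orthogonal, which gives (ii).

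\emph{Proof of (iii).} For $r>0$, the polynomial \eqref{longitudinal} has no imaginary root. Indeed, the imaginary part of $P$ would force $z=0$ or $z^2=-c_*^2r^2$, and at these points $P$ is positive and negative, respectively. By the expansions above and continuity, all roots have negative real part for every $r>0$. The same holds for \eqref{transverse}. By compactness, (iii) holds when $r$ is bounded away from zero and $y$ is small.

At $r=0$, the matrix $\mc A(y,0)$ has the semisimple eigenvalue zero with multiplicity four. Its other eigenvalues are near $-4/\chi$ and $-4/\la$. For small $r$, the block of $\mc A(y,r\omega)$ that belongs to the small eigenvalues is smoothly conjugate to $-ir(\mathfrak A^0)^{-1}\mathfrak A^j\omega_j+O(r^2)$. The leading term is the symbol of the ideal radiation fluid at the state $y$. For every small $y$ it is diagonalizable, with imaginary eigenvalues of multiplicities $1,2,1$.

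Hence, locally in $\omega$, this block splits smoothly into three blocks of the form $ir\mathsf s_j(y,\omega)I+r^2B_j(y,\omega)+O(r^3)$, with $\mathsf s_j$ real. At $y=0$, the small roots of \eqref{transverse} and \eqref{longitudinal} are
\[
z=-\frac\eta4r^2+O(r^3),\qquad z=\pm\frac{ir}{\sqrt3}-\frac\eta6r^2+O(r^3).
\]
So the eigenvalues of $B_j$ have negative real part at $y=0$, and therefore for small $y$. This proves (iii) for small $r$.

\end{document}
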